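\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\kk}{\mathsf k}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Roots and the generators of quantum dynamical semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every strongly continuous semigroup of completely positive contractions on the compact operators of a separable Hilbert space has a generator of Lindblad form, with unbounded coefficients. Nothing is assumed about the domain of the generator or about invariant states. The theorem covers all unital trace preserving quantum dynamical semigroups. The Lindblad operators are obtained by differentiating the roots of a unit in the associated product system. For an arbitrary unital quantum dynamical semigroup on $\B(H)$, we show that it has the standard Lindblad form if and only if its minimal dilation is of type I, and that the index is then the least possible number of Lindblad operators. The dilation is spatial if and only if some pure state moves with finite speed.
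\end{abstract}

\maketitle

\section{Introduction}

A central problem in the theory of open quantum systems is to describe the generators of quantum dynamical semigroups. These are the continuous semigroups of normal completely positive contractions on $\B(H)$. In the norm continuous case the answer is the theorem of Gorini, Kossakowski and Sudarshan (\cite{GKS}) and Lindblad (\cite{Lin}): the generator is
\begin{equation}\label{gksl}
a\mapsto K^*a+aK+\sum_i L_i^*aL_i
\end{equation}
with bounded coefficients. Most semigroups met in practice are not norm continuous. Davies (\cite{Dav77}) showed that (\ref{gksl}) still defines a semigroup, its minimal solution, when $K$ generates a contraction semigroup and the $L_i$ are defined on the domain of $K$ and satisfy a dissipativity inequality. Semigroups arising in this way are called standard.

The converse direction is much less understood. Davies (\cite{Dav79}) obtained a representation of the form (\ref{gksl}) for semigroups with an invariant pure state. Holevo (\cite{Hol95}) obtained one for generators given as forms on a dense domain. Androulakis and Ziemke (\cite{AZ}) worked under the assumption that the domain algebra of the generator contains an operator of rank one. Each of these results assumes that some regular vectors are available from the start. Some hypothesis is needed, since non-standard semigroups exist (\cite{Hol96}, \cite{SHW}). This leaves two questions.

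\smallskip
\emph{Does Lindblad's theorem hold for every strongly continuous semigroup of completely positive contractions on the $C^*$-algebra $\K(H)$ of compact operators? In general, which quantum dynamical semigroups are standard?}
\smallskip

The semigroups in the first question are the quantum Feller semigroups. As far as we know, that question has been open even for unital trace preserving semigroups. For trace symmetric semigroups, Cipriani and Sauvageot (\cite{CS}) give a representation of a different kind, by a derivation with values in a bimodule.

There is a parallel problem in dilation theory. A unital quantum dynamical semigroup has a minimal dilation to an $E_0$-semigroup (\cite{Bha}), and hence a product system in the sense of Arveson (\cite{Arv89}). The product system is of type I if its units generate it, of type II if it has units which do not generate it, and of type III if it has none. Bounded generators give type I (\cite{Pow99a}, \cite{Arv99}). So do the quantized convolution semigroups studied by Markiewicz (\cite{Mar}). A related theorem of Tsirelson (\cite{Tsi}) says that Brownian motions in the unitary group generate classical noises.

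Our approach rests on the notion of a root of a unit, due to Bhat, Lindsay and Mukherjee (\cite{BLM}). A root is a section of the product system which is additive with respect to the unit and orthogonal to it. They showed that one unit together with its roots generates the type I part. We let the roots act on $H$ and differentiate at time zero. The unit supplies $K$, and the roots supply the operators $L_i$ together with their domain. So no regular vectors have to be assumed.

Section 2 collects the facts we need about minimal solutions and inclusion systems. In Section 3 we construct $K$ and $L_i$ from a unit and its roots, and show that they describe the derivative of the semigroup on every compact operator. We then answer the second question (Theorem \ref{typeI}): \emph{a semigroup is standard if and only if its product system is generated by a unit and its roots. For a unital semigroup this means that the minimal dilation is of type I, and the index is then the least possible number of Lindblad operators.}

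In Section 4 we turn to the existence of units. A unit exists if and only if some pure state has a Lipschitz orbit (Theorem \ref{spatial}). A unit also exists if a single projection of rank one has a norm continuous orbit (Proposition \ref{greedy}). This last statement is the crucial step, as it produces a unit with no assumption on rates. In Section 5 we combine it with a maximum principle to answer the first question (Theorem \ref{main}): \emph{every quantum Feller semigroup is standard.} We also determine the exact domain of its generator.

Several ingredients have precedents. A link between the standard form and type I is suggested by the bounded case and by dilations on Fock space, and we claim no credit for expecting it. Proposition \ref{derivative} is close to the work of Journ\'e (\cite{Jou}) and Fagnola (\cite{Fag93}) on cocycles in Fock space. The trajectory in Proposition \ref{greedy} resembles the orthogonal jump process of Di\'osi (\cite{Dio}). The passage from product vectors to a unit is in the spirit of Arveson's work on decomposable vectors (\cite{Arv97b}).

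\section{Standard semigroups and inclusion systems}

Throughout, $H$ is a non-zero separable Hilbert space, and inner products are linear in the second variable. For $\varphi\in H$ and any Hilbert space $E$, we write $S_\varphi=1\otimes\langle\varphi|:E\otimes H\to E$. We fix a free ultrafilter $\U$ on $\mathbb N$.

\begin{defn}
A quantum dynamical semigroup is a semigroup $T=(T_t)_{t\ge0}$ of normal completely positive contractions on $\B(H)$ such that $T_0=\mathrm{id}$ and $t\mapsto T_t(a)$ is weak$^*$ continuous for each $a$. It is said to be Feller if $T_t(\K(H))\subset\K(H)$ for all $t$.
\end{defn}

We write $T_{*t}$ for the predual semigroup on the trace class.

\begin{rem}\label{feller}
Feller semigroups are the same as strongly continuous semigroups of completely positive contractions on $\K(H)$. Indeed, the restriction of a Feller semigroup to $\K(H)$ is weakly continuous, and hence strongly continuous. Conversely, given a semigroup on $\K(H)$, take its bidual. For a density operator $\rho$ we have $T_{*t}\rho\to\rho$ weak$^*$ as $t\to0$, and $\tr T_{*t}\rho\le1$. These imply convergence in trace norm.
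\end{rem}

\begin{defn}
A Lindblad pair $(K,L)$ consists of the generator $K$ of a strongly continuous contraction semigroup $C=(C_t)$ on $H$, and a linear map $L:D(K)\to\kk\otimes H$, for some Hilbert space $\kk$, such that
\[
\|L\psi\|^2\le-2\re\ip{\psi}{K\psi},\qquad \psi\in D(K).
\]
We call $\dim\kk$ the multiplicity of the pair.
\end{defn}

The operators $L_i$ in (\ref{gksl}) are the components of $L$ in an orthonormal basis of $\kk$. Put $\|\psi\|_K^2=\|\psi\|^2+\|K\psi\|^2$. Then $\|L\psi\|\le\|\psi\|_K$. For $\psi\in D(K)$ define a normal functional on $\B(H)$ by
\[
\LL_\psi(a)=\ip{K\psi}{a\psi}+\ip{\psi}{aK\psi}+\ip{L\psi}{(1\otimes a)L\psi}.
\]
The following theorem is due to Davies (\cite{Dav77}). For this formulation see \cite{CF} and Chapter 3 of \cite{Fag99}.

\begin{thm}\label{davies}
Let $(K,L)$ be a Lindblad pair. The formulae $T^{(0)}_t(a)=C_t^*aC_t$ and
\begin{equation}\label{dyson}
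\ip{\psi}{T^{(n+1)}_t(a)\psi}=\int_0^t\ip{LC_s\psi}{(1\otimes T^{(n)}_{t-s}(a))LC_s\psi}\,ds,\qquad\psi\in D(K),
\end{equation}
define normal completely positive maps. Their sum $T^{\min}_t=\sum_nT^{(n)}_t$ is a quantum dynamical semigroup, and it solves the equation
\begin{equation}\label{backward}
\ip{\psi}{T_t(a)\psi}=\ip{\psi}{a\psi}+\int_0^t\LL_\psi(T_s(a))\,ds,\qquad a\in\B(H),\ \psi\in D(K).
\end{equation}
Every quantum dynamical semigroup $T$ solving (\ref{backward}) satisfies $T_t(a)\ge T_t^{\min}(a)$ for $a\ge0$.
\end{thm}

\begin{defn}
A quantum dynamical semigroup is said to be standard if it is the semigroup $T^{\min}$ of some Lindblad pair.
\end{defn}

From now on $T$ is a fixed quantum dynamical semigroup. We recall its product system (\cite{BS}, \cite{BM}). Take a minimal Stinespring representation
\[
T_t(a)=V_t^*(1\otimes a)V_t,\qquad V_t:H\to E_t\otimes H.
\]
Minimality means that the vectors $S_\varphi V_t\psi$ are total in $E_t$. The operator $(1\otimes V_t)V_s$ also represents $T_{s+t}$, and this gives associative isometries $E_{s+t}\to E_s\otimes E_t$. So $(E_t)$ is an inclusion system. Let $\E=(\E_t)_{t>0}$ be the algebraic product system it generates (Section 2 of \cite{BLM}).

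We write the product in $\E$ as $xy$, and regard $E_t$ as a subspace of $\E_t$. The subspaces $E_{t_1}\cdots E_{t_n}$ with $\sum t_i=t$ increase under refinement, and their union is dense in $\E_t$. We regard $V_t$ as a contraction from $H$ to $\E_t\otimes H$, so that $V_{s+t}=(1\otimes V_t)V_s$. For $x\in\E_t$ set
\[
V(x)=(\langle x|\otimes1)V_t\in\B(H).
\]
The map $x\mapsto V(x)$ is conjugate linear, and
\[
\|V(x)\|\le\|x\|,\qquad V(xy)=V(y)V(x),\qquad \ip{\varphi}{V(x)\psi}=\ip{x}{S_\varphi V_t\psi}.
\]
In particular $V(x)=0$ if and only if $x\perp E_t$.

\begin{defn}\label{unitroot}
A unit of $T$ is a family of unit vectors $u_t\in\E_t$ such that $u_{s+t}=u_su_t$ and $V(u_t)\to1$ strongly as $t\to0$. A root of $u$ is a family $b_t\in\E_t$ such that
\[
b_{s+t}=b_su_t+u_sb_t,\qquad \ip{u_t}{b_t}=0,\qquad s,t>0.
\]
\end{defn}

We put $u_0=1$. The two summands of $b_{s+t}$ are orthogonal. So $t\mapsto\|b_t\|^2$ is additive and non-negative, and hence linear. By polarization, $\ip{b_t}{b'_t}=t\ip{b_1}{b'_1}$. It follows that the roots of $u$ form a Hilbert space with inner product $\ip{b}{b'}=\ip{b_1}{b'_1}$.

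The next theorem is used only to translate our results into the language of $E_0$-semigroups. Part (i) is in \cite{BS}, \cite{Mar} and \cite{BM}. Part (ii) is the correspondence of units in \cite{Arv97a}, combined with the uniqueness of lifts of units from an inclusion system (\cite{BM}). Part (iii) is in Section 3 of \cite{BLM}.

\begin{thm}\label{dictionary}
Suppose $T$ is unital, and let $\theta$ be its minimal dilation.

(i) $\E$ can be identified with the product system of intertwiners of $\theta$, in such a way that $V(x)=x^*|_H$.

(ii) The units of $T$ are then exactly the normalized measurable units of $\E$.

(iii) Any such unit and its measurable roots generate the type I part of $\E$. The dimension of the space of these roots is the index of $\theta$.
\end{thm}

In this situation every root is measurable. Indeed, $t\mapsto b_tu_{n-t}$ is norm continuous on $(0,n)$, and $\ip{x_t}{b_t}=\ip{x_tu_{n-t}}{b_tu_{n-t}}$ for every section $x$.

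\begin{lem}\label{lift}
Let $C$ be a strongly continuous contraction semigroup on $H$ such that $a\mapsto T_t(a)-C_t^*aC_t$ is completely positive for every $t$. Then there are a unit $u$ and $\lambda\ge0$ with $V(u_t)=e^{\lambda t}C_t$.
\end{lem}

Proof: By hypothesis and minimality, $(1\otimes a)V_t\psi\mapsto aC_t\psi$ extends to a contraction $E_t\otimes H\to H$. It intertwines $1\otimes a$ with $a$, so it equals $\langle c_t|\otimes1$ for some $c_t\in E_t$ with $\|c_t\|\le1$. Thus $V(c_t)=C_t$.

Since $V(c_sc_t)=V(c_{s+t})$, the projection of $c_sc_t$ onto $E_{s+t}$ is $c_{s+t}$. So $c$ is a unit of the inclusion system. By Theorem 10 of \cite{BM} it lifts to a family $\hat c_t\in\E_t$ with $\hat c_{s+t}=\hat c_s\hat c_t$, whose projection onto $E_t$ is $c_t$. The projection of $\hat c_t$ onto $E_{t_1}\cdots E_{t_n}$ is $c_{t_1}\cdots c_{t_n}$, and hence $\|\hat c_t\|\le1$. The function $\|\hat c_t\|$ is multiplicative, and is non-zero for small $t$. So it equals $e^{-\lambda t}$ for some $\lambda\ge0$. Take $u_t=e^{\lambda t}\hat c_t$. \qed

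\section{Roots and Lindblad operators}

Suppose $u$ is a unit of $T$. Then $C_t=V(u_t)$ is a strongly continuous contraction semigroup. Let $K$ be its generator, and let $\kk$ be the Hilbert space of roots of $u$. The evaluation map $\iota_t:\kk\to\E_t$, $b\mapsto b_t$, satisfies $\iota_t^*\iota_t=t1$. Define
\[
Y_t\psi=V_t\psi-u_t\otimes C_t\psi,\qquad A_t=(\iota_t^*\otimes1)V_t=(\iota_t^*\otimes1)Y_t.
\]
Thus $Y_t$ takes values in $u_t^\perp\otimes H$, and $A_t:H\to\kk\otimes H$ satisfies $(\langle b|\otimes1)A_t=V(b_t)$. The additivity of roots gives
\begin{equation}\label{cocycle}
A_{s+t}=(1\otimes C_t)A_s+A_tC_s.
\end{equation}
Since $V_t$ is a contraction, for $\psi\in D(K)$ we have
\begin{equation}\label{bounds}
\|Y_t\psi\|^2\le\|\psi\|^2-\|C_t\psi\|^2\le t\|\psi\|_K^2,\qquad
\|A_t\psi\|\le\sqrt t\,\|Y_t\psi\|\le t\|\psi\|_K.
\end{equation}

By a $\tau$-grid in $[0,t]$ we mean the intersection of $[0,t-\tau]$ with a coset of $\tau\mathbb Z$.

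\begin{lem}\label{riemann}
Let $\tau_m\to0$. Let $B_m:D(K)\to\kk'\otimes H$ be linear maps with $\|B_m\xi\|\le M\tau_m\|\xi\|_K$, and let $B\xi$ be the weak limit of $B_m\xi/\tau_m$ along $\U$. Then for $\xi\in D(K)$ and any $\tau_m$-grids $\Lambda_m$ in $[0,t]$,
\[
\sum_{r\in\Lambda_m}(1\otimes C_{t-r-\tau_m})B_mC_r\xi\longrightarrow\int_0^t(1\otimes C_{t-s})BC_s\xi\,ds
\]
weakly along $\U$.
\end{lem}

Proof: Fix $\eta\in\kk'\otimes H$. The set $\{C_s\xi:s\le t\}$ is compact for $\|\cdot\|_K$, and the set $\{(1\otimes C_s^*)\eta:s\le t\}$ is norm compact. The forms $\ip{\,\cdot\,}{\tau_m^{-1}B_m\,\cdot\,}$ are uniformly bounded, so they converge uniformly on the product of these two sets. After pairing with $\eta$, we may therefore replace $B_m$ by $\tau_mB$. What remains is a Riemann sum of a continuous function. \qed

\begin{prop}\label{derivative}
For $\psi\in D(K)$ the limit $L\psi=\lim_{t\to0}A_t\psi/t$ exists in norm, and $(K,L)$ is a Lindblad pair. Moreover,
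\begin{equation}\label{rootformula}
A_t\psi=\int_0^t(1\otimes C_{t-s})LC_s\psi\,ds.
\end{equation}
\end{prop}

Proof: Put $\tau_m=2^{-m}$. By (\ref{bounds}) we can define $L\psi$ as the weak limit of $A_{\tau_m}\psi/\tau_m$ along $\U$. Iterating (\ref{cocycle}) over the grid $\Lambda_m$ which starts at $0$, we get
\[
\Big\|A_t\psi-\sum_{r\in\Lambda_m}(1\otimes C_{t-r-\tau_m})A_{\tau_m}C_r\psi\Big\|\le\tau_m\|\psi\|_K.
\]
Now Lemma \ref{riemann} gives (\ref{rootformula}). The integrand there is norm continuous in $(s,t)$, so $A_t\psi/t\to L\psi$ in norm. Finally, by (\ref{bounds}),
\[
\|L\psi\|^2\le\lim_{t\to0}t^{-1}(\|\psi\|^2-\|C_t\psi\|^2)=-2\re\ip{\psi}{K\psi}.\qed
\]

We call $(K,L)$ the Lindblad pair of the unit $u$. The next lemma shows that there are enough roots to account for all first order effects.

\begin{lem}\label{enough}
Let $\tau_m\to0$, and let $y_m\in\E_{\tau_m}$ be orthogonal to $u_{\tau_m}$, with $\|y_m\|^2/\tau_m\to\sigma<\infty$. Then there is a root $b$ with $\|b\|^2\le\sigma$ such that, for every $\xi\in D(K)$,
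\[
V(y_m)\xi/\tau_m\longrightarrow(\langle b|\otimes1)L\xi\quad\text{weakly along }\U.
\]
\end{lem}

Proof: We have $V(y_m)=(\langle y_m|\otimes1)Y_{\tau_m}$. By (\ref{bounds}), Lemma \ref{riemann} applies to $B_m=V(y_m)$, with $\kk'=\mathbb C$. Let $B$ be the limit operator. For a $\tau_m$-grid $\Lambda_m$ in $[0,t]$ consider the grid sum
\[
g_m=\sum_{r\in\Lambda_m}u_r\,y_m\,u_{t-r-\tau_m}\in\E_t.
\]
Its terms are orthogonal to each other and to $u_t$. So $\|g_m\|^2\le t\|y_m\|^2/\tau_m$. Let $b_t$ be the weak limit of $g_m$ along $\U$. Then $b_t\perp u_t$ and $\|b_t\|^2\le\sigma t$. Lemma \ref{riemann} gives
\begin{equation}\label{Vb}
V(b_t)\xi=\int_0^tC_{t-s}BC_s\xi\,ds,\qquad\xi\in D(K).
\end{equation}

We claim that $b_t$ does not depend on the choice of the grids. By (\ref{Vb}), $\ip{b_t}{z}$ does not depend on them for $z\in E_t$. A grid sum in $\E_{s+t}$ has the form
\begin{equation}\label{split}
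g_m'u_t+u_sg_m''+e_m,
\end{equation}
where $g_m'\in\E_s$ and $g_m''\in\E_t$ are grid sums, and $e_m$ consists of at most one term. So $\|e_m\|\le\|y_m\|\to0$. By induction on $n$, the number $\ip{b_t}{z}$ does not depend on the grids for $z\in E_{t_1}\cdots E_{t_n}$. Such vectors are dense, and the claim follows.

Passing to the limit in (\ref{split}) now shows that $b$ is a root. Divide (\ref{Vb}) by $t$ and let $t\to0$. By Proposition \ref{derivative} we get $(\langle b|\otimes1)L\xi=B\xi$. \qed

\begin{thm}\label{compactform}
Let $(K,L)$ be the Lindblad pair of a unit of $T$. Then for all $a\in\K(H)$ and $\psi\in D(K)$,
\begin{equation}\label{form}
\lim_{t\to0}\frac{\ip{\psi}{T_t(a)\psi}-\ip{\psi}{a\psi}}{t}=\LL_\psi(a).
\end{equation}
\end{thm}

Proof: We have
\[
\ip{\psi}{T_t(a)\psi}=\ip{C_t\psi}{aC_t\psi}+\ip{Y_t\psi}{(1\otimes a)Y_t\psi}.
\]
The first summand contributes the two terms of $\LL_\psi(a)$ which involve $K$. By (\ref{bounds}), it is enough to treat the second summand for $a=|\varphi\rangle\langle\varphi|$. Put $y(t)=S_\varphi Y_t\psi$ and $\ell=S_\varphi L\psi\in\kk$. We must show that $\|y(t)\|^2/t\to\|\ell\|^2$.

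Since $\iota_t^*y(t)/t\to\ell$ and $\|\iota_t^*y(t)\|\le\sqrt t\,\|y(t)\|$, the lower limit is at least $\|\ell\|^2$. Let $\sigma$ be the upper limit, which is finite by (\ref{bounds}). Choose $\tau_m\to0$ along which it is attained, and apply Lemma \ref{enough} to $y_m=y(\tau_m)$. As $y_m\perp u_{\tau_m}$, we have
\[
\ip{\varphi}{V(y_m)\psi}=\ip{y_m}{S_\varphi V_{\tau_m}\psi}=\|y_m\|^2.
\]
Dividing by $\tau_m$ and passing to the limit, we obtain $\sigma=\ip{b}{\ell}\le\sqrt\sigma\,\|\ell\|$. Hence $\sigma\le\|\ell\|^2$. \qed

Next we identify the minimal semigroup of $(K,L)$. Set $G_t=\mathbb Cu_t\oplus\iota_t(\kk)$. Then $G_{s+t}\subset G_sG_t$. Let $\F_t$ be the closed span of all $G_{t_1}\cdots G_{t_n}$ with $\sum t_i=t$. Thus $\F$ is the product subsystem generated by $u$ and its roots. Denote by $P_{\F_t}$ the projection onto $\F_t$.

\begin{prop}\label{standardpart}
The minimal semigroup of the Lindblad pair of $u$ is given by
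\[
T^{\min}_t(a)=V_t^*(P_{\F_t}\otimes a)V_t.
\]
In particular $T^{\min}_t(a)\le T_t(a)$ for $a\ge0$, and $T^{\min}=T$ if and only if $\F=\E$.
\end{prop}

Proof: Let $\pi=\{0=s_0<\dots<s_N=t\}$ be a partition, with $\delta_j=s_j-s_{j-1}$. Let $\Pi_\pi^{(n)}$ be the projection onto the closed span of those products in $G_{\delta_1}\cdots G_{\delta_N}$ which have $n$ factors given by roots and all other factors given by $u$. For fixed $n$ these projections increase under refinement. Their limits, for $n=0,1,\dots$, are mutually orthogonal and have sum $P_{\F_t}$. Put
\[
\Phi^{(n)}_\pi(a)=V_t^*(\Pi^{(n)}_\pi\otimes a)V_t.
\]
It suffices to prove the following claim. If $\pi_m$ is a partition of $[0,t_m]$, where $t_m\to t>0$ and the mesh tends to zero, then $\Phi^{(n)}_{\pi_m}(a)\to T_t^{(n)}(a)$ weakly.

For $n=0$ this is clear. Assume it for $n$. The projection onto $\iota_\delta(\kk)$ is $\delta^{-1}\iota_\delta\iota_\delta^*$. Decomposing according to the position of the first root, we get for $\psi\in D(K)$
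\[
\ip{\psi}{\Phi_\pi^{(n+1)}(a)\psi}=\sum_j\delta_j\,\ip{\eta_j}{(1\otimes\Phi^{(n)}_{\pi^j}(a))\eta_j},\qquad
\eta_j=\delta_j^{-1}A_{\delta_j}C_{s_{j-1}}\psi.
\]
Here $\pi^j$ is the part of $\pi$ to the right of $s_j$, shifted to start at $0$. If that part is a single point, $\Phi^{(n)}_{\pi^j}(a)$ is read as $a$ for $n=0$ and as $0$ otherwise.

The sum is the integral of a step function which is bounded by $\|a\|\|\psi\|_K^2$. Fix $s\in(0,t)$, and for $\pi=\pi_m$ choose $j$ with $s\in(s_{j-1},s_j]$. By Proposition \ref{derivative} and (\ref{bounds}), $\eta_j\to LC_s\psi$ in norm. By the induction hypothesis, $\Phi^{(n)}_{\pi^j}(a)\to T^{(n)}_{t-s}(a)$ weakly. Dominated convergence and (\ref{dyson}) prove the claim for $n+1$.

If $\F=\E$, then clearly $T^{\min}=T$. Conversely, if $T^{\min}=T$, take $a=1$. We find that the range of $V_t$ lies in $\F_t\otimes H$. So $E_t\subset\F_t$ for every $t$, and $\F=\E$. \qed

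\begin{thm}\label{typeI}
A quantum dynamical semigroup $T$ is standard if and only if it has a unit which, together with its roots, generates $\E$.

Suppose $T$ is unital. Then $T$ is standard if and only if its minimal dilation is of type I. In that case the index of the dilation is the least multiplicity of a Lindblad pair whose minimal semigroup is $T$.
\end{thm}

Proof: The condition is sufficient by Proposition \ref{standardpart}.

Conversely, suppose $T$ is the minimal semigroup of a pair $(K',L')$, with multiplicity space $\kk'$ and functionals $\LL'_\psi$. By Theorem \ref{davies} and Lemma \ref{lift}, there is a unit $u$ whose Lindblad pair $(K,L)$ has $K=K'+\lambda$ with $\lambda\ge0$. Differentiate (\ref{backward}) for $(K',L')$ at $t=0$ and compare with (\ref{form}). This gives $\LL_\psi=\LL'_\psi$ on $\K(H)$, and so on $\B(H)$ by normality.

Hence the minimal semigroup of $(K,L)$ solves the equation (\ref{backward}) of $(K',L')$. By Theorem \ref{davies} it dominates $T$. By Proposition \ref{standardpart} it is also dominated by $T$. So it equals $T$, and $\F=\E$. The statement about type I now follows from Theorem \ref{dictionary}.

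It remains to compare multiplicities. The identity $\LL_\psi=\LL'_\psi$ reads
\[
\ip{L'\psi}{(1\otimes a)L'\psi}=2\lambda\ip{\psi}{a\psi}+\ip{L\psi}{(1\otimes a)L\psi}.
\]
Polarize and take $a$ of rank one. For finite sums we get
\[
\Big\|\sum_iS_{\varphi_i}L\psi_i\Big\|\le\Big\|\sum_iS_{\varphi_i}L'\psi_i\Big\|.
\]
The vectors $S_\varphi L\psi$ are total in $\kk$. Indeed, if a root $b$ is orthogonal to all of them, then $V(b_t)=0$ by (\ref{rootformula}), so $b_t\perp E_t$ for all $t$. By additivity $b_t$ is orthogonal to every $E_{t_1}\cdots E_{t_n}$, and so $b=0$. Thus a contraction maps a subspace of $\kk'$ onto a dense subspace of $\kk$, and $\dim\kk\le\dim\kk'$. For unital $T$, the number $\dim\kk$ is the index, and it is attained by the pair $(K,L)$. \qed

\section{Existence of units}

For a unit vector $\psi\in H$, which will be clear from the context, we write
\[
P=|\psi\rangle\langle\psi|,\qquad x_t=S_\psi V_t\psi\in\E_t.
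\]
Then $\|x_t\|\le1$, and $\ip{z}{x_t}=\ip{\psi}{V(z)\psi}$ for $z\in\E_t$.

\begin{lem}\label{compactness}
Let $\psi$ be a unit vector and $t_0>0$. Suppose that for every large $m$ there is $y_m\in\E_{2^{-m}}$ with $\|y_m\|\le1$ such that
\[
\re\ip{\psi}{V(y_m)^j\psi}\ge\tfrac12\qquad\text{whenever }j2^{-m}\le t_0.
\]
Then $T$ has a unit.
\end{lem}

Proof: For a dyadic rational $t>0$, let $v_t\in\E_t$ be the weak limit along $\U$ of the powers $y_m^{2^mt}$. Weak limits of bounded families respect tensor products. So $v_{s+t}=v_sv_t$ and $\|v_t\|\le1$. The operators $C_t=V(v_t)$ form a contraction semigroup over the positive dyadic rationals, and the maps
\[
a\mapsto T_t(a)-C_t^*aC_t=V_t^*\big((1-|v_t\rangle\langle v_t|)\otimes a\big)V_t
\]
are completely positive. The function $\chi(t)=\ip{\psi}{C_t\psi}$ satisfies $\re\chi(t)\ge1/2$ for $t\le t_0$.

For $a\in\B(H)$ we have
\begin{align*}
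\|C_ta\psi-aC_t\psi\|^2&\le\|V_ta\psi-(1\otimes a)V_t\psi\|^2\\
&=\ip{a\psi}{T_t(1)a\psi}-2\re\ip{a\psi}{T_t(a)\psi}+\ip{\psi}{T_t(a^*a)\psi},
\end{align*}
and this tends to $0$ as $t\to0$. Taking $a=|\varphi\rangle\langle\psi|$, we see that $C_t-\chi(t)1\to0$ strongly.

Suppose $t_n\to0$ and $\chi(t_n)\to\omega$. Then $C_{jt_n}\to\omega^j1$ strongly, so $\re\omega^j\ge1/2$ for all $j\ge1$. Since $|\omega|\le1$, this forces $\omega=1$, for otherwise the Ces\`aro means of $\omega^j$ tend to $0$. Hence $C_t\to1$ strongly. It follows that $C$ extends to a strongly continuous contraction semigroup on $[0,\infty)$. Complete positivity of $T_t-C_t^*(\cdot)C_t$ passes to the limit, and Lemma \ref{lift} applies. \qed

\begin{thm}\label{spatial}
For a quantum dynamical semigroup $T$ the following are equivalent.

(i) $T$ has a unit.

(ii) There is a Lindblad pair for which (\ref{form}) holds for all $a\in\K(H)$ and $\psi\in D(K)$.

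(iii) There is a projection $P$ of rank one with $\|T_{*t}P-P\|_1=O(t)$ as $t\to0$.

For unital $T$, these conditions fail exactly when the minimal dilation is of type III.
\end{thm}

Proof: That (i) implies (ii) is Theorem \ref{compactform}. Assume (ii), and take a unit vector $\psi\in D(K)$. The functionals $(T_{*t}P-P)/t$, for $0<t\le1$, are pointwise bounded on $\K(H)$. The uniform boundedness principle gives (iii).

Assume (iii), say $\|T_{*t}P-P\|_1\le Mt$ with $M>0$. For $\varphi\in H$ we have
\[
\ip{\varphi}{V(x_t)\psi}=\ip{S_\psi V_t\psi}{S_\varphi V_t\psi}=\ip{\psi}{T_t(|\psi\rangle\langle\varphi|)\psi}=\ip{\varphi}{(T_{*t}P)\psi}.
\]
So $\|V(x_t)\psi-\psi\|\le Mt$. As $V(x_t)$ is a contraction, $\|V(x_t)^j\psi-\psi\|\le Mjt$. Now Lemma \ref{compactness} applies with $y_m=x_{2^{-m}}$ and $t_0=1/(2M)$. The last assertion follows from Theorem \ref{dictionary}. \qed

Condition (iii) prescribes a rate of convergence in the predual. We now show that on $\B(H)$ itself, norm convergence at any rate is enough. The idea is to follow a trajectory whose jumps always land in $\psi^\perp$. From there the system is unlikely to return to $\psi$ in a short time, so jumps must be rare.

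\begin{prop}\label{greedy}
Suppose there is a projection $P=|\psi\rangle\langle\psi|$ of rank one such that $\|T_t(P)-P\|\to0$ as $t\to0$. Then $T$ has a unit.
\end{prop}

Proof: Put $\epsilon=1/250$ and $\delta=\epsilon^4/4$. Choose $t_0>0$ such that $\|T_s(P)-P\|\le\delta$ for $s\le2t_0$. Fix $\tau=2^{-m}\le t_0$ and let $N=\lfloor t_0/\tau\rfloor$.

First we construct the trajectory. Set $\xi_0=\psi$. Given $\xi_{j-1}$, choose a unit vector $y_j\in\E_\tau$ such that $S_\psi V_\tau\xi_{j-1}$ is a non-negative multiple of $y_j$. Set $\xi_j=V(y_j)\xi_{j-1}$, and write
\[
V_\tau\xi_{j-1}=y_j\otimes\xi_j+\zeta_j.
\]
Then $\ip{\psi}{\xi_j}\ge0$ and $\zeta_j\perp y_j\otimes H$. By the choice of $y_j$, we also have $(1\otimes P)\zeta_j=0$. For $a\in\B(H)$,
\[
\ip{\xi_{j-1}}{T_\tau(a)\xi_{j-1}}=\ip{\xi_j}{a\xi_j}+\ip{\zeta_j}{(1\otimes a)\zeta_j}.
\]
Taking $a=1$ gives $\|\xi_j\|\le1$ and $\sum_j\|\zeta_j\|^2\le1$. Now let $l\le2N$. Take $a=T_{(l-j)\tau}(P)$ and sum over $j\le l$. We obtain
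\begin{align*}
1-\delta\le\ip{\psi}{T_{l\tau}(P)\psi}
&=\ip{\psi}{\xi_l}^2+\sum_{j=1}^l\ip{\zeta_j}{(1\otimes(T_{(l-j)\tau}(P)-P))\zeta_j}\\
&\le\ip{\psi}{\xi_l}+\delta.
\end{align*}
Therefore
\begin{equation}\label{stay}
\|\xi_l-\psi\|\le2\sqrt\delta=\epsilon^2,\qquad l\le2N.
\end{equation}

Next we replace the vectors $y_j$ by a single vector. For $0\le k\le N$ put $z_k=y_{k+1}\cdots y_{k+N}\in\E_{N\tau}$. Since $V(z_k)\xi_k=\xi_{k+N}$, the estimate (\ref{stay}) gives $\|V(z_k)\psi-\psi\|\le2\epsilon^2$. So $\re\ip{z_k}{x_{N\tau}}\ge1-2\epsilon^2$, and $\|z_k-x_{N\tau}\|\le2\epsilon$. Hence $\|z_k-z_0\|\le4\epsilon$, and
\[
\prod_{j=1}^N|\ip{y_j}{y_{j+k}}|=|\ip{z_0}{z_k}|\ge1-8\epsilon^2.
\]
Using $1-p\le-\log p$, we get
\[
\sum_{j=1}^N\big(1-|\ip{y_j}{y_{j+k}}|\big)\le9\epsilon^2.
\]
Summing over $k=1,\dots,N-1$ gives $\sum_{i,j\le N}(1-|\ip{y_i}{y_j}|)\le18N\epsilon^2$. So one of the vectors $y_1,\dots,y_N$, call it $y$, satisfies
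\[
\sum_{j=1}^N\big(1-|\ip{y}{y_j}|\big)\le18\epsilon^2.
\]
For $l\le N$ it follows that $|\ip{y^l}{y_1\cdots y_l}|\ge1-18\epsilon^2$. So $y^l$ is within $6\epsilon$ of a unimodular multiple of $y_1\cdots y_l$. By (\ref{stay}), $V(y)^l\psi$ is within $7\epsilon$ of a unimodular multiple of $\psi$.

Finally we adjust the phase. As $7\epsilon<1/32$, Lemma \ref{phase} of Appendix A gives $\omega$ with $|\omega|=1$ such that $\|V(\bar\omega y)^l\psi-\psi\|\le1/2$ for all $l\le N$. This holds for every large $m$, with the same $t_0$. Lemma \ref{compactness} completes the proof. \qed

\section{Every Feller semigroup is standard}

We need one more ingredient, a maximum principle for compact operators.

\begin{lem}\label{maximum}
Let $(K,L)$ be a Lindblad pair, and let $d$ be a compact operator such that $\LL_\psi(d)=\ip{\psi}{d\psi}$ for all $\psi\in D(K)$. Then $d=0$.
\end{lem}

Proof: Taking real and imaginary parts, we may assume that $d$ is self-adjoint. Suppose $d\ne0$. After a change of sign, $\mu=\|d\|$ is an eigenvalue of $d$, with a unit eigenvector $\varphi$. Put $g=\mu1-d\ge0$. Since $\LL_\psi(1)\le0$, we have for $\psi\in D(K)$
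\[
2\re\ip{K\psi}{g\psi}\le\LL_\psi(g)\le-\ip{\psi}{d\psi}.
\]
Apply this to $C_s\psi$ and integrate. We get
\[
\ip{C_t\psi}{gC_t\psi}-\ip{\psi}{g\psi}\le-\int_0^t\ip{C_s\psi}{dC_s\psi}\,ds.
\]
By density this holds for all $\psi\in H$. For $\psi=\varphi$ the left side is non-negative, because $g\varphi=0$. The right side is $-\mu t+o(t)$. This is a contradiction. \qed

\begin{thm}\label{main}
Let $T$ be a strongly continuous semigroup of completely positive contractions on $\K(H)$, with generator $Z$. Then there is a Lindblad pair $(K,L)$ with the following properties.

(i) The normal extension of $T$ to $\B(H)$ is the minimal semigroup of $(K,L)$. In particular it is standard.

(ii) For $a,f\in\K(H)$, we have $a\in D(Z)$ and $Z(a)=f$ if and only if
\[
\ip{K\psi}{a\psi}+\ip{\psi}{aK\psi}+\ip{L\psi}{(1\otimes a)L\psi}=\ip{\psi}{f\psi}\qquad\text{for all }\psi\in D(K).
\]

If the normal extension is unital, then its minimal dilation is of type I.
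\end{thm}

Proof: By Remark \ref{feller}, the normal extension is a quantum dynamical semigroup. We denote it again by $T$. By Proposition \ref{greedy} it has a unit. Let $(K,L)$ be the Lindblad pair of this unit. Theorem \ref{compactform} gives
\begin{equation}\label{Z}
\LL_\psi(a)=\ip{\psi}{Z(a)\psi},\qquad a\in D(Z),\ \psi\in D(K).
\end{equation}
This is one direction of (ii). For the other, suppose $\LL_\psi(a)=\ip{\psi}{f\psi}$ for all $\psi\in D(K)$. Put $a'=(1-Z)^{-1}(a-f)$. By (\ref{Z}), the compact operator $d=a-a'$ satisfies the hypothesis of Lemma \ref{maximum}. So $a=a'\in D(Z)$ and $Z(a)=f$.

To prove (i), let $f\ge0$ be compact, and consider
\[
r=\int_0^\infty e^{-t}T_t(f)\,dt=(1-Z)^{-1}f,\qquad r_0=\int_0^\infty e^{-t}T^{\min}_t(f)\,dt,
\]
the second integral being taken in the weak$^*$ sense. By Proposition \ref{standardpart}, $0\le r_0\le r$. So $r_0$ is compact. The Laplace transform of (\ref{backward}) gives $\LL_\psi(r_0)=\ip{\psi}{(r_0-f)\psi}$. By (\ref{Z}), also $\LL_\psi(r)=\ip{\psi}{(r-f)\psi}$. Lemma \ref{maximum} shows that $r=r_0$.

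The function $t\mapsto T_t(f)-T^{\min}_t(f)$ is positive and weakly continuous, so it vanishes identically. By normality, $T=T^{\min}$. The last assertion follows from Theorem \ref{typeI}. \qed

\begin{cor}
A quantum dynamical semigroup $T$ on $\B(H)$ is standard in each of the following cases. If it is also unital, its minimal dilation is of type I.

(i) $\tr T_t(a)\le\tr a$ for all $t$ and all $a\ge0$. This includes all trace preserving semigroups and all trace symmetric semigroups.

(ii) There is an injective positive compact operator $h$ such that $T_t(h)$ is compact for every $t$.

(iii) For each $t$ there is a random contraction $X_t$ such that $T_t(a)=\mathbb E[X_t^*aX_t]$.
\end{cor}

Proof: We check that $T$ is Feller. In case (i), $T_t$ maps operators of finite rank into the trace class. In case (ii), $0\le T_t(h^{1/2}ah^{1/2})\le\|a\|T_t(h)$ for $a\ge0$, and the operators $h^{1/2}ah^{1/2}$ span a dense subspace of $\K(H)$. In case (iii), the expectation is a Bochner integral in $\K(H)$ whenever $a$ is compact. \qed

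\begin{rem}
For a standard semigroup, (\ref{backward}) says that $\rho=|\psi\rangle\langle\psi|$ lies in the domain of the predual generator for every $\psi\in D(K)$, and is mapped to
\[
|K\psi\rangle\langle\psi|+|\psi\rangle\langle K\psi|+\sum_i|L_i\psi\rangle\langle L_i\psi|.
\]
So for every Feller semigroup the usual master equation holds in trace norm on a dense family of pure states.
\end{rem}

\begin{rem}
The Feller hypothesis cannot be dropped. An $E_0$-semigroup is its own minimal dilation, and there are $E_0$-semigroups of type II (\cite{Pow99b}) and of type III (\cite{Pow87}). By Theorems \ref{typeI} and \ref{spatial}, a unital semigroup of type II satisfies (\ref{form}) for some Lindblad pair but is not standard, while one of type III satisfies (\ref{form}) for no Lindblad pair. We do not give a complete description of the generators in these two cases.
\end{rem}

\section*{Appendix A: Adjusting a phase}

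The following lemma is a variant of the Hyers--Ulam stability of additive functions.

\begin{lem}\label{phase}
Let $c$ be a contraction on $H$, let $\psi$ be a unit vector, and let $N\ge1$ and $0<\kappa\le1/32$. Suppose there are unimodular numbers $\omega_l$ with $\|c^l\psi-\omega_l\psi\|\le\kappa$ for $1\le l\le N$. Then there is a unimodular number $\omega$ with $\|(\omega c)^l\psi-\psi\|\le16\kappa$ for $1\le l\le N$.
\end{lem}

Proof: Put $\omega_0=1$. For $j+l\le N$ we have $|\omega_{j+l}-\omega_j\omega_l|\le3\kappa$, so the angle between these two numbers is less than $5\kappa$. Starting with $\theta_0=0$, choose successively real numbers $\theta_l$ with $\omega_l=e^{i\theta_l}$ and $|\theta_{l+1}-\theta_l-\theta_1|\le5\kappa$.

The defect $\Delta(j,l)=\theta_{j+l}-\theta_j-\theta_l$ lies within $5\kappa$ of $2\pi\mathbb Z$. It vanishes for $l=0$, and it changes by at most $10\kappa$ when $l$ increases by one. Since $20\kappa<2\pi$, induction on $l$ gives $|\Delta(j,l)|\le5\kappa$.

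Put $\omega=e^{-i\theta_N/N}$ and $\alpha_l=\theta_l-l\theta_N/N$. Then $\alpha$ has the same defect as $\theta$, and $\alpha_0=\alpha_N=0$. Let $\mu=\max_l|\alpha_l|$. For $l\le N/2$, comparison with $\alpha_{2l}$ gives $|\alpha_l|\le(\mu+5\kappa)/2$. For $l>N/2$ we have
\[
|\alpha_l|\le|\alpha_{N-l}|+5\kappa\le(\mu+15\kappa)/2.
\]
Hence $\mu\le15\kappa$, and $\|(\omega c)^l\psi-\psi\|\le\kappa+|e^{i\alpha_l}-1|\le16\kappa$. \qed

\end{document}
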